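\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\bk}{\mathbf k}
\newcommand{\bl}{\mathbf l}
\newcommand{\bm}{\mathbf m}
\newcommand{\zm}{\zeta^{\mathfrak m}}
\newcommand{\llangle}{\langle\!\langle}
\newcommand{\rrangle}{\rangle\!\rangle}
\DeclareMathOperator{\ad}{ad}

\title[An integral version of Hoffman's conjecture]{An integral version of Hoffman's conjecture and a basis of symmetric multiple zeta values}
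\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every multiple zeta value is a linear combination, with odd denominators, of the values $\zeta(k_1,\dots,k_r)$ with all $k_i\in\{2,3\}$. This sharpens Hoffman's conjecture, which was proved over $\Q$ by Brown. The proof uses no motives: we evaluate Drinfeld's pentagon equation in a mod $2$ form of a representation found by Naef and Willwacher. Together with Brown's theorem, this determines the ring of motivic multiple zeta values modulo $2$ and its depth filtration. We also obtain an explicit basis of motivic symmetric multiple zeta values modulo $\zeta(2)$, and hence an explicit spanning set of the conjectured size for finite multiple zeta values.
\end{abstract}

\maketitle

\section{Introduction}

Let $\bk=(k_1,\dots,k_r)$ be an index, that is, a sequence of positive integers. Its weight is $k_1+\dots+k_r$ and its depth is $r$. For $k_1\geq2$ it defines the multiple zeta value
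\[
\zeta(\bk)=\sum_{n_1>\dots>n_r>0}n_1^{-k_1}\cdots n_r^{-k_r}.
\]
We call $\bk$ a \emph{Hoffman index} if all its entries are $2$ or $3$. Hoffman \cite{Hoffman} conjectured that the values at these indices span all multiple zeta values over $\Q$, and Brown \cite{Brown} proved it. Brown shows that the motivic lifts of these values are linearly independent, and concludes by a dimension count in the category of mixed Tate motives \cite{DG}. Such a count gives no control over the coefficients.

Two integral results are known. Hirose, Maesaka, Seki and Watanabe \cite{HMSW} showed that the values with all $k_i\geq2$ span over $\Z$; this family is exponentially larger than Hoffman's. Hirose and Sato \cite{HS} showed that alternating multiple zeta values expand in Deligne's basis with odd denominators. For Hoffman's basis, every odd prime occurs in some denominator (Remark~\ref{rem:odd}), and to our knowledge it was open whether the prime $2$ ever does. Machide's calculations with the double shuffle relations modulo $2$ \cite{Machide} suggest that it does not, and they show a Pascal triangle in the depth-graded dimensions. The recent proof of the Deligne--Drinfeld conjecture \cite{OpenAI,Willwacher} implies that the associator relations give all motivic relations over $\Q$, but that statement does not determine the lattice spanned by the multiple zeta values. Here we determine this lattice at the prime $2$.

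\medskip
{\bf Pentagonal series and main results.}
Let $\cU$ be the graded ring with generators $t_{12},t_{13},t_{23},t_{24},t_{34}$ of weight one and relations
\begin{equation}\label{eq:U}
\begin{aligned}
[t_{12},t_{34}]&=0, & [t_{12}+t_{23},t_{13}]&=0, & [t_{12}+t_{13},t_{23}]&=0,\\
[t_{24},t_{13}]&=0, & [t_{24}+t_{34},t_{23}]&=0, & [t_{24}+t_{23},t_{34}]&=0.
\end{aligned}
\end{equation}
These relations say that $t_{12}$ and $t_{24}$ act by derivations on the free ring in the other three generators. Hence $\cU\cong\Z\langle t_{13},t_{23},t_{34}\rangle\otimes\Z\langle t_{12},t_{24}\rangle$ is a free abelian group. It is the subring of the four-strand Drinfeld--Kohno algebra generated by the $t_{ij}$ other than $t_{14}$.

A noncommutative power series $G$ is \emph{group-like} if it has constant term $1$ and $\Delta G=G\otimes G$, where the letters are primitive. We write $\langle G,W\rangle$ for the coefficient of a word $W$ in $G$.

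\begin{defi}
Let $R$ be a commutative ring. A group-like series $\Phi\in R\llangle x,y\rrangle$ is \emph{pentagonal} if
\begin{align}
\Phi(x,0)=\Phi(0,y)&=1, \label{eq:norm}\\
\Phi(x,y)\,\Phi(y,x)&=1, \label{eq:dual}\\
\Phi(t_{12},t_{23}+t_{24})\,\Phi(t_{13}+t_{23},t_{34})
&=\Phi(t_{23},t_{34})\,\Phi(t_{12}+t_{13},t_{24}+t_{34})\,\Phi(t_{12},t_{23}), \label{eq:pent}
\end{align}
where \eqref{eq:pent} is read in the completion of $\cU\otimes R$.
\end{defi}

These conditions are weight-homogeneous polynomial equations over $\Z$ in the coefficients of $\Phi$. Let $\Z_{(2)}$ be the ring of rational numbers with odd denominator, and let $\cF=\bigoplus_n\cF_n$ be the graded $\Z_{(2)}$-algebra defined by these equations. It carries a universal pentagonal series $\Phi$. Products of coefficients of $\Phi$ expand by the shuffle product, so $\cF_n$ is spanned by the coefficients of the $2^n$ words of length $n$. For any index $\bk$ put
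\[
Z(\bk)=(-1)^r\langle\Phi,x^{k_1-1}y\cdots x^{k_r-1}y\rangle\in\cF .
\]
Drinfeld's associator $\Phi_{KZ}$ is pentagonal \cite{Drinfeld}; see \cite[Section~1]{EF} for the conventions and for its coefficients. It defines a ring morphism $\cF\to\mathbb R$ that sends $Z(\bk)$ to $\zeta(\bk)$ whenever $k_1\geq2$.

\begin{ex}\label{ex:low}
Expansions in products of single zeta values have even denominators, as in $\zeta(3,2)=3\zeta(2)\zeta(3)-\frac{11}{2}\zeta(5)$. In Hoffman's basis the classical evaluations read
\begin{gather*}
\zeta(4)=\tfrac43\zeta(2,2),\qquad \zeta(3,1)=\tfrac13\zeta(2,2),\qquad
\zeta(5)=\tfrac45\zeta(3,2)+\tfrac65\zeta(2,3),\\
\zeta(4,2)=2\zeta(3,3)-\tfrac{16}{9}\zeta(2,2,2),\qquad
\zeta(3,2,1)=6\zeta(3,3)-\tfrac{59}{9}\zeta(2,2,2).
\end{gather*}
\end{ex}

\begin{thm}[Hoffman's conjecture over $\Z_{(2)}$]\label{thm:main}
The $\Z_{(2)}$-module $\cF_n$ is spanned by the $Z(\bl)$, where $\bl$ runs over the Hoffman indices of weight $n$. In particular, every multiple zeta value of weight $n$ can be written as
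\[
\zeta(\bk)=\sum_{\bl}c_{\bl}\,\zeta(\bl),\qquad c_\bl\in\Z_{(2)}.
\]
The coefficients can be chosen so that the following hold.
\begin{enumerate}
\item If the depth of $\bl$ exceeds that of $\bk$, then $c_\bl\in2\Z_{(2)}$.
\item If all $k_i\geq2$ and some $k_i\geq4$, then $c_\bl\in2\Z_{(2)}$ for every $\bl$.
\end{enumerate}
\end{thm}

The proof needs only Drinfeld's relations, so it is also a proof of Hoffman's conjecture without motives. If we add Brown's independence theorem, we get an exact description of the motivic lattice.

\begin{thm}\label{thm:motivic}
The algebra $\cF$ is isomorphic to the $\Z_{(2)}$-span of the motivic multiple zeta values, and the $Z(\bl)$ for Hoffman indices $\bl$ are a basis. The quotient $\cF/2\cF$ is the shuffle algebra over $\F_2$ on the two letters $2$ and $3$. For the filtration of $\cF/2\cF$ by depth we have
\[
\sum_{n,r}\dim\operatorname{gr}_r(\cF_n/2\cF_n)\,s^nt^r=\frac1{1-(s^2+s^3)t},
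\qquad\text{that is,}\qquad
\dim\operatorname{gr}_r(\cF_n/2\cF_n)=\binom r{n-2r}.
\]
\end{thm}

The last formula is the mod $2$ counterpart of the Broadhurst--Kreimer conjecture \cite{BK}.

Our third result concerns the symmetric and finite multiple zeta values $\zeta_S(\bk)$ and $\zeta_\cA(\bk)$ of Kaneko and Zagier \cite{Kaneko}, recalled in Section~\ref{sec:finite}. Yasuda \cite{Yasuda} proved that the symmetric values, taken all together, span the multiple zeta values. Kaneko and Zagier conjecture that the finite values of weight $n$ span a space whose dimension is the number of Hoffman indices of weight $n-3$. Candidate bases have been proposed on numerical grounds \cite{Zhao}, but we know of no explicit family of that size which has been proved to span.

\begin{thm}\label{thm:sym}
Let $n\geq3$, and let $\bl$ run over the Hoffman indices of weight $n-3$. The motivic symmetric values $\zm_S(1,\bl,2)$ are a $\Q$-basis of the motivic multiple zeta values of weight $n$ modulo $\zm(2)$. The values $\zeta_\cA(1,\bl,2)$ span the finite multiple zeta values of weight $n$ over $\Q$.
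\end{thm}

\subsection*{Origin of the method}
Reduction modulo $2$ and the coordinates $x^2,y,[x,y]$ come from OpenAI's proof of the Deligne--Drinfeld conjecture \cite{OpenAI} and from Willwacher's version of it \cite{Willwacher}. The two representations used below are mod $2$ forms of those with which Naef and Willwacher \cite[Section~2]{NW} compute the odd Grothendieck--Teichm\"uller Lie algebra. These papers treat Lie solutions of the linearized equations. Markarian \cite{Markarian} interprets the argument through the covering $z\mapsto z^2$. He gives reconstruction formulas for level two associators and for pro-$2$ groups, building on \cite{HS}. What we add is a reconstruction formula for group-like series in characteristic $2$ that is \emph{linear} in the coefficients, the identification of its free parameters with Hoffman's elements, and the congruence behind Theorem~\ref{thm:sym}.

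\subsection*{AI usage statement}
This paper was written by an AI system. Its calculations have not been checked by computer.

\section{Proof of the integral Hoffman conjecture}\label{sec:proof}

\subsection{ABC coordinates in characteristic two}
Throughout this section $R$ is a commutative $\F_2$-algebra, so that $[a,b]=ab+ba$ and $[a,[a,b]]=[a^2,b]$. Spaces and operators defined over $\F_2$ are extended to $R$ and completed by weight where needed. Series are only evaluated on elements or operators of positive weight.

Let $T=\F_2\langle A,B,C\rangle$, where $B$ has weight one and $A,C$ have weight two. Define an algebra morphism
\[
\iota\colon T\to\F_2\langle x,y\rangle,\qquad \iota(A)=x^2,\quad\iota(B)=y,\quad\iota(C)=[x,y].
\]
The three images are primitive, so $\iota$ respects coproducts.

\begin{lemma}\label{lem:abc}
The map $\iota$ is injective. Every group-like $G\in R\llangle x,y\rrangle$ with $\langle G,x\rangle=0$ is the image of a unique series in $R\llangle A,B,C\rrangle$, and this series is group-like.
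\end{lemma}
\begin{proof}
The subalgebra $\iota(T)$ contains $x^2$ and is stable under $[x,-]$. Hence $\iota(T)+\iota(T)x$ is a subalgebra, and so equals $\F_2\langle x,y\rangle$. The Hilbert series of $T\oplus Tx$ is $(1+s)/(1-s-2s^2)=1/(1-2s)$. Therefore $\iota$ is injective and the sum is direct.

The derivation $\partial_x$ with $\partial_xx=1$ and $\partial_xy=0$ kills $\iota(T)$. It thus sends $t_0+t_1x$ to $t_1$ for $t_0,t_1\in\iota(T)$. On the other hand $\partial_x=(\mathrm{id}\otimes\langle-,x\rangle)\Delta$, so $\partial_xG=\langle G,x\rangle G=0$. Hence $G$ lies in the image of $\iota$. Its preimage is group-like because $\iota\otimes\iota$ is injective.
\end{proof}

Fix a pentagonal series $\Phi$ over $R$, and define group-like series $P$ and $f$ by
\[
\Phi(x,y)=P(x^2,y,[x,y]),\qquad f(B,C)=P(0,B,C).
\]
By \eqref{eq:norm} we have $P(A,0,0)=1$ and $f(B,0)=1$. If each of $a,b,c$ commutes with each of $a',b',c'$, then group-likeness gives
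\begin{equation}\label{eq:product}
P(a+a',b+b',c+c')=P(a,b,c)\,P(a',b',c').
\end{equation}
In particular,
\begin{equation}\label{eq:drop}
P(a+a',b,c)=P(a,b,c)\qquad\text{if $a'$ commutes with $a$, $b$ and $c$.}
\end{equation}

\subsection{The map \texorpdfstring{$\Lambda$}{Lambda}}
Consider the following derivations of $T$. The first two have weight one and the third has weight two.
\begin{equation}\label{eq:der}
\begin{array}{c|ccc}
 &A&B&C\\\hline
U&[A,B]&C&[A,B]+[B,C]\\
E&[A,B]&0&[A,B]\\
D&[A,C]&0&[A,B^2]
\end{array}
\end{equation}
Define a weight-preserving linear map $\Lambda\colon\F_2\langle B,C\rangle\to T$ recursively on words by
\begin{equation}\label{eq:Lambda}
\Lambda(1)=1,\qquad \Lambda(mB)=\Lambda(m)B+E(\Lambda(m)),\qquad\Lambda(mC)=\Lambda(m)C+D(\Lambda(m)).
\end{equation}
For example, $\Lambda([B,C])=[B,C]+[A,B]$ and $\Lambda(C^2)=C^2+[A,B^2]$.

\begin{thm}\label{thm:structure}
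For every pentagonal series over $R$ we have $P=\Lambda(f)$. Moreover, $f=F(C,[B,C])$ for a group-like series $F\in R\llangle v,w\rrangle$.
\end{thm}

The proof occupies Sections~\ref{sec:rep}--\ref{sec:shape}. We first deduce Theorem~\ref{thm:main}.

We identify words in $v,w$ with Hoffman indices through $v\leftrightarrow2$ and $w\leftrightarrow3$. Since $\iota(C)=[x,y]$ and $\iota([B,C])=[x,y^2]$, the word $\bl=(l_1,\dots,l_s)$ is sent to
\[
M(\bl)=[x,y^{l_1-1}]\cdots[x,y^{l_s-1}].
\]
For an index $\bk$ put $W(\bk)=xy^{k_1-1}\cdots xy^{k_r-1}$, and let $\overline\bk$ be the reversed index.

\begin{lemma}\label{lem:words}
Suppose that all entries of $\bk$ are at least $2$, and let $\bl$ be a Hoffman index. Then $\langle M(\bl),W(\bk)\rangle$ is $1$ if $\bk=\bl$, and $0$ otherwise.
\end{lemma}
\begin{proof}
The word $W(\bk)$ does not contain $xx$ and does not end in $x$. Expand $M(\bl)$, and suppose that some factor contributes its term $y^{l_i-1}x$. The last such factor is either at the end, or is followed by a term beginning with $x$. In both cases the resulting word is not $W(\bk)$. The only remaining term is $W(\bl)$.
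\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $R=\cF/2\cF$ with its universal series. The inverse of a group-like series is its antipode. So \eqref{eq:dual} says that the coefficient of a word is unchanged when we reverse the word and exchange $x$ with $y$. Hence, for every index $\bk$,
\begin{equation}\label{eq:dualword}
\langle\Phi,W(\bk)\rangle=Z(\overline\bk)\quad\text{in }R.
\end{equation}
Every word occurring in $\iota(P-f)$ contains $xx$. By Theorem~\ref{thm:structure} and Lemma~\ref{lem:words}, if all $k_i\geq2$ then
\begin{equation}\label{eq:coeffs}
Z(\overline\bk)=
\begin{cases}
\langle F,\bk\rangle&\text{if $\bk$ is a Hoffman index,}\\
0&\text{otherwise}
\end{cases}
\qquad\text{in }R.
\end{equation}
Let $m(\bl)\in\F_2\langle B,C\rangle$ be the word $\bl$ evaluated at $v=C$, $w=[B,C]$. Theorem~\ref{thm:structure} now reads
\begin{equation}\label{eq:explicit}
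\Phi=\sum_{\bl\text{ Hoffman}}Z(\overline\bl)\,\iota\Lambda(m(\bl)).
\end{equation}
The polynomials $\iota\Lambda(m(\bl))$ have coefficients in $\F_2$. So the $Z(\bl)$ of weight $n$ span $\cF_n/2\cF_n$. As $\cF_n$ is finitely generated, Nakayama's lemma shows that they span $\cF_n$.

It remains to control the parity of the coefficients. Give $A,B,C$ the degrees $2,0,1$ in $x$. Then $E$ does not lower this degree, and $D$ raises it by one. If $\bl$ has depth $s$, every word of $m(\bl)$ has $s$ letters $C$. By \eqref{eq:Lambda}, every word of $\iota\Lambda(m(\bl))$ then has at least $s$ letters $x$. If $\bk$ has depth $r$, the word $W(\overline\bk)$ has exactly $r$ letters $x$. Thus \eqref{eq:dualword} and \eqref{eq:explicit} express $Z(\bk)$, modulo $2\cF_n$, through Hoffman indices of depth at most $r$. In the situation of (2), equation \eqref{eq:coeffs} gives $Z(\bk)\in2\cF_n$. Expanding the remainder in $2\cF_n$ in Hoffman elements proves (1) and (2) in $\cF$. Finally we apply the morphism $\cF\to\mathbb R$.
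\end{proof}

\subsection{A representation of \texorpdfstring{$\cU$}{U}}\label{sec:rep}
Put $h=A+B^2+C$ and $K=[U,E]$. We claim that
\begin{equation}\label{eq:ids}
U(h)=E(h)=K(h)=0,\qquad U^2=\ad_h,\qquad K=D+\ad_A .
\end{equation}
The first equalities are read off from \eqref{eq:der}. The other two are identities between derivations, so it suffices to check them on the generators $A,B,h$. We have
\begin{gather*}
U^2(A)=[A,B^2]+[A,C]=[h,A],\qquad U^2(B)=[A,B]+[B,C]=[h,B],\\
K(A)=[A,C],\qquad K(B)=[A,B],\qquad D(h)=[A,h],
\end{gather*}
which proves the claim.

Let $\eta$ be a central variable of weight $-1$ with $\eta^2=0$, and consider the space $T[\eta]=T\oplus T\eta$. An element of $T[\eta]$, when used as an operator, acts by left multiplication. The derivations of $T$ act $\eta$-linearly. Let $\partial_\eta$ send $t_0+t_1\eta$ to $t_1$, so that $\partial_\eta^2=0$ and $[\partial_\eta,\eta]=1$.

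\begin{lemma}\label{lem:rep}
The following operators of weight one define an action of $\cU$ on $T[\eta]$:
\[
t_{12}=U+B+C\eta,\quad t_{13}=\partial_\eta+h\eta,\quad t_{23}=B+C\eta,\quad t_{24}=E,\quad t_{34}=A\eta .
\]
\end{lemma}
\begin{proof}
Using \eqref{eq:der} and \eqref{eq:ids} we compute
\begin{equation}\label{eq:brackets}
\begin{gathered}
[t_{12},t_{34}]=(U(A)+[B,A])\eta=0,\qquad [t_{24},t_{13}]=E(h)\eta=0,\\
[t_{12}+t_{23},t_{13}]=U(h)\eta=0,\qquad
[t_{12},t_{23}]=[t_{13},t_{23}]=C+([A,B]+[B,C])\eta,\\
[t_{24},t_{23}]=[t_{24},t_{34}]=[t_{23},t_{34}]=[A,B]\eta .
\end{gathered}
\end{equation}
In characteristic $2$ these give the six relations \eqref{eq:U}.
\end{proof}

\subsection{Reconstruction of \texorpdfstring{$P$}{P} from \texorpdfstring{$f$}{f}}
The next lemma turns a multiplicative identity into a linear one.

\begin{lemma}\label{lem:factor}
Let $\lambda$ be a weight-preserving morphism from $T$ to a graded $\F_2$-algebra. Let $e_1,e_2$ be elements of that algebra, of weights $1$ and $2$, such that
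\begin{equation}\label{eq:comm}
[e_1,\lambda(t)]=\lambda(E(t)),\qquad[e_2,\lambda(t)]=\lambda(D(t))\qquad\text{for all }t\in T.
\end{equation}
Then every group-like $G\in R\llangle B,C\rrangle$ satisfies
\[
G\bigl(e_1+\lambda(B),e_2+\lambda(C)\bigr)=G(e_1,e_2)\,\lambda(\Lambda(G)).
\]
\end{lemma}
\begin{proof}
For a word $m$ write $\Delta m=\sum m'\otimes m''$. We show by induction on the length that
\[
m\bigl(e_1+\lambda(B),e_2+\lambda(C)\bigr)=\sum m'(e_1,e_2)\,\lambda(\Lambda(m'')).
\]
By \eqref{eq:comm} and \eqref{eq:Lambda},
\[
\lambda(\Lambda(m''))\,(e_1+\lambda(B))=e_1\,\lambda(\Lambda(m''))+\lambda(\Lambda(m''B)).
\]
This matches $\Delta(mB)=\sum(m'B\otimes m''+m'\otimes m''B)$, and the step from $m$ to $mC$ is the same. The lemma follows by linearity, since $\Delta G=G\otimes G$.
\end{proof}

\begin{prop}\label{prop:recon}
We have $P=\Lambda(f)$.
\end{prop}
\begin{proof}
We evaluate \eqref{eq:pent} in the representation of Lemma~\ref{lem:rep}, writing each factor as $\Phi(a,b)=P(a^2,b,[a,b])$. Besides \eqref{eq:brackets} we need
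\[
t_{13}^2=h,\qquad[t_{13},t_{34}]=A,\qquad[t_{12},t_{24}]=K+[A,B]\eta .
\]
These formulas show that the operators $a^2$, $b$ and $[a,b]$ are $\eta$-linear for each of the five factors. They therefore descend to $T[\eta]/\eta T[\eta]=T$.

Let $\kappa$ be right multiplication by $h$ on $T$. It commutes with all left multiplications and, by \eqref{eq:ids}, with $E$ and $K$. Since $U^2=\ad_h=h+\kappa$, the operator induced by $t_{12}^2$ is
\[
(U+B)^2=U^2+C+B^2=A+\kappa .
\]
The induced operators for the five factors are as follows.
\[
\begin{array}{cc|ccc|c}
a&b&a^2&b&[a,b]&P(a^2,b,[a,b])\\\hline
t_{12}&t_{23}+t_{24}&A+\kappa&E+B&K+C&f(E+B,K+C)\\
t_{13}+t_{23}&t_{34}&A&0&A&f(0,A)\\
t_{23}&t_{34}&B^2&0&0&1\\
t_{12}+t_{13}&t_{24}+t_{34}&B^2+\kappa&E&K+A&f(E,K+A)\\
t_{12}&t_{23}&A+\kappa&B&C&P(A,B,C)
\end{array}
\]
The last column follows from \eqref{eq:drop}. For the first row we use that $A$ commutes with $E+B$ and with $K+C$, because $E(A)=[A,B]$ and $K(A)=[A,C]$. For the fourth row we use that $B$ commutes with $E$ and with $K+A$, because $E(B)=0$ and $K(B)=[A,B]$.

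Since $A$ commutes with $E+B$ and $K+C$, equation \eqref{eq:product} merges the first two factors into one. The pentagon equation becomes
\[
f(E+B,K+A+C)=f(E,K+A)\,P(A,B,C).
\]
Now let $\lambda$ be the action by left multiplication, and put $e_1=E$ and $e_2=K+A$. These satisfy \eqref{eq:comm}, by \eqref{eq:ids}. By Lemma~\ref{lem:factor} the left-hand side equals $f(E,K+A)\,\Lambda(f)$. We cancel the invertible operator $f(E,K+A)$ and apply both sides to $1\in T$.
\end{proof}

\subsection{A second representation and the shape of \texorpdfstring{$f$}{f}}\label{sec:shape}
Let $z$ and $c$ be free generators of weights one and two. Define derivations of $\F_2\langle z,c\rangle$ by
\[
\delta_1z=c,\quad\delta_1c=0,\qquad\delta_2z=z^2,\quad\delta_2c=[z,c].
\]
Evaluating on $z$ and $c$ shows that $\delta_1^2=\delta_2^2=[\delta_1,\delta_2]=0$. As before, elements of $\F_2\langle z,c\rangle$ act on it by left multiplication.

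\begin{prop}\label{prop:shape}
There is a group-like series $F\in R\llangle v,w\rrangle$ with $f=F(C,[B,C])$.
\end{prop}
\begin{proof}
Define $\lambda\colon T\to\operatorname{End}(\F_2\langle z,c\rangle)$ by $\lambda(A)=z^2$, $\lambda(B)=\delta_1$ and $\lambda(C)=c$. Put $e_1=\delta_1+\delta_2$ and $e_2=c$. The commutators with the generators are
\[
\begin{array}{c|ccc}
&\lambda(A)&\lambda(B)&\lambda(C)\\\hline
[e_1,-]&[z,c]&0&[z,c]\\
{[e_2,-]}&[z^2,c]&0&0
\end{array}
\]
We also have $\lambda([A,B])=[z,c]$, $\lambda([A,C])=[z^2,c]$ and $\lambda([A,B^2])=0$. So \eqref{eq:comm} holds. Since $[z,\delta_1]=c$, we have $\lambda(P)=\Phi(z,\delta_1)$. Lemma~\ref{lem:factor} and Proposition~\ref{prop:recon} then give
\[
1=f(\delta_2,0)=f(\delta_1+\delta_2,c)\,\Phi(z,\delta_1).
\]
By \eqref{eq:dual} and $\delta_1^2=0$,
\begin{equation}\label{eq:second}
f(\delta_1+\delta_2,c)=\Phi(\delta_1,z)=P(0,z,c)=f(z,c).
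\end{equation}

The series $f$ is group-like and $\langle f,B\rangle=0$. We apply Lemma~\ref{lem:abc} with $B,C$ in place of $x,y$, and obtain $f=G(B^2,C,[B,C])$ for a group-like series $G(u,v,w)$. Since $(\delta_1+\delta_2)^2=0$ and $[\delta_1+\delta_2,c]=[z,c]$, equation \eqref{eq:second} reads
\[
G(0,c,[z,c])=G(z^2,c,[z,c]).
\]
By Lemma~\ref{lem:abc} again, $z^2$, $c$ and $[z,c]$ generate a free algebra. Hence $G(u,v,w)=G(0,v,w)$, and we take $F=G(0,v,w)$.
\end{proof}

Propositions~\ref{prop:recon} and~\ref{prop:shape} together prove Theorem~\ref{thm:structure}.

\section{Motivic and finite multiple zeta values and the proofs of Theorems~\ref{thm:motivic} and~\ref{thm:sym}}

\subsection{Recollection: Motivic multiple zeta values}
Let $\cH=\bigoplus_n\cH_n$ be the graded $\Q$-algebra spanned by the motivic multiple zeta values $\zm(\bk)$, as in \cite{Brown}. Their generating series is pentagonal. This is the standard fact that the associator relations are motivic; it comes from the motivic structure on the fundamental groupoids of $M_{0,4}$ and $M_{0,5}$ \cite{DG}. We thus have a morphism $\cF\to\cH$ with $Z(\bk)\mapsto\zm(\bk)$.

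\begin{thm}[Brown \cite{Brown}]\label{thm:brown}
The elements $\zm(\bl)$, for Hoffman indices $\bl$, are linearly independent over $\Q$.
\end{thm}

We also use that $\zm(2j)$ and $\zm(\{2\}^j)$ are rational multiples of $\zm(2)^j$, with the same nonzero factors as for the real values \cite[Sections~2--3]{Brown}. Here $\{2\}^j$ denotes $j$ entries equal to $2$.

\subsection{Recollection: Symmetric and finite multiple zeta values}\label{sec:finite}
For an index $\bk$ put
\begin{equation}\label{eq:sym}
Z_S(\bk)=\sum_{i=0}^r(-1)^{k_1+\dots+k_i}Z(k_i,\dots,k_1)\,Z(k_{i+1},\dots,k_r)\in\cF .
\end{equation}
Its images in $\mathbb R$ and in $\cH$ are the shuffle-regularized symmetric values $\zeta_S(\bk)$ and $\zm_S(\bk)$. The formula shows that $Z_S(\overline\bk)=\pm Z_S(\bk)$.

The finite value $\zeta_\cA(\bk)$ is the element of $\cA=\prod_p\F_p/\bigoplus_p\F_p$ whose component at $p$ is $\sum_{p>n_1>\dots>n_r>0}n_1^{-k_1}\cdots n_r^{-k_r}$. The following theorem rests on the integrality of $p$-adic multiple zeta values and on their relation with harmonic sums. We need it only for the last sentence of Theorem~\ref{thm:sym}.

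\begin{thm}[Akagi--Hirose--Yasuda, Chatzistamatiou, Jarossay; see \cite{Kaneko,Rosen}]\label{thm:ahy}
There is a morphism of $\Q$-algebras $\cH/\zm(2)\cH\to\cA$ that sends $\zm_S(\bk)$ to $\zeta_\cA(\bk)$ for every index $\bk$.
\end{thm}

\subsection{A congruence for symmetric values}

\begin{prop}\label{prop:cong}
For every Hoffman index $\bl$, possibly empty,
\[
Z_S(1,\bl,2)\equiv Z(\bl,3)\pmod{2\cF}.
\]
\end{prop}
\begin{proof}
We work over $R=\cF/2\cF$ with the notation of Section~\ref{sec:proof}. By \eqref{eq:sym}, $Z_S(\bk)$ is the coefficient of $y\,x^{k_1-1}y\cdots x^{k_r-1}y$ in $\Phi^{-1}y\Phi$. Exchanging $x$ with $y$ and using \eqref{eq:dual}, we get
\begin{equation}\label{eq:adj}
Z_S(2,\bl,1)=\langle\Phi x\Phi^{-1},W(2,\bl)\,xx\rangle .
\end{equation}
Let $\theta$ be the derivation of $T$ induced by $[x,-]$, so that $\theta A=0$, $\theta B=C$ and $\theta C=[A,B]$. Then $\Phi x\Phi^{-1}=x+\iota(\theta(P)P^{-1})$.

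Let $J\subset T$ be spanned by the words that have a letter $A$ before their last position. It is a two-sided ideal, and it is stable under $\theta$, $E$ and $D$. Every word occurring in $\iota(J)$ either ends in $x^4$ or contains $xx$ to the left of some $y$. So $J$ does not contribute to \eqref{eq:adj}, and we compute modulo $J$.

For $m\in\F_2\langle B,C\rangle$ define $m_B$ and $m_C$ by $m=\text{const}+m_BB+m_CC$. Let $\theta_0$ be the derivation of $\F_2\langle B,C\rangle$ with $\theta_0B=C$ and $\theta_0C=0$. Modulo $J$ we have
\begin{align*}
E(m)&\equiv m_CBA,& D(m)&\equiv m_CB^2A,& \theta(m)&\equiv\theta_0(m)+m_CBA,\\
E(mA)&\equiv mBA,& D(mA)&\equiv mCA,& \theta(mA)&\equiv\theta_0(m)A .
\end{align*}
Hence $\Lambda(m)\equiv m+q(m)A$, where the linear map $q$ is determined by
\[
q(1)=0,\qquad q(mB)=(q(m)+m_C)B,\qquad q(mC)=q(m)C+m_CB^2 .
\]
It follows that
\[
\theta\Lambda(m)\equiv\theta_0(m)+g(m)A,\qquad\text{where }g(m)=m_CB+\theta_0q(m).
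\]

Write $v=C$ and $w=[B,C]=\theta_0(B^2)$. Both are killed by $\theta_0$, and $g(v)=B$, $g(w)=B^2+C$. We claim that
\begin{equation}\label{eq:g}
g(mv)=g(m)v,\qquad g(mw)=g(m)w
\end{equation}
for every nonempty product $m$ of factors $v$ and $w$. For such $m$ we have $m=m_BB+m_CC$, and $\theta_0m=0$ gives $\theta_0(m_C)=m_B$. Therefore
\[
g(mv)=mB+\theta_0q(m)\,C+m_BB^2+m_Cw=(\theta_0q(m)+m_CB)\,C .
\]
Next, the recursion gives $q(mw)=q(m)w+m_C(BC+B^3)+mB$, and $(mw)_C=mB$. Hence
\begin{align*}
g(mw)&=mB^2+\theta_0q(m)\,w+m_B(BC+B^3)+m_C(C^2+wB+B^2C)+mC\\
&=\theta_0q(m)\,w+m_C(CB^2+wB+B^2C)=(\theta_0q(m)+m_CB)\,w .
\end{align*}
This proves \eqref{eq:g}.

Write $F=1+vF_v+wF_w$. Theorem~\ref{thm:structure} and \eqref{eq:g} give
\[
\theta(P)\equiv\bigl(BF_v+(B^2+C)F_w\bigr)A\pmod J .
\]
Right multiplication by $P^{-1}$ does not change this class, because $P^{-1}$ has constant term $1$. The word $W(2,\bl)$ begins with $x$, so only the term $CF_w$ contributes to \eqref{eq:adj}. By Lemma~\ref{lem:words} and \eqref{eq:coeffs},
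\[
Z_S(2,\bl,1)=\langle F_w,\bl\rangle=\langle F,(3,\bl)\rangle=Z(\overline\bl,3).
\]
Reversing the index on the left and replacing $\bl$ by $\overline\bl$ proves the proposition.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:motivic} and~\ref{thm:sym}}

\begin{proof}[Proof of Theorem~\ref{thm:motivic}]
The $Z(\bl)$ span $\cF$ by Theorem~\ref{thm:main}, and their images in $\cH$ are independent by Theorem~\ref{thm:brown}. So they are a basis, and $\cF\to\cH$ is injective. The image contains every motivic multiple zeta value and is spanned by some of them, so it is their $\Z_{(2)}$-span.

By \eqref{eq:coeffs}, the classes of the $Z(\bl)$ in $\cF/2\cF$ are the coefficients of the group-like series $F$, up to reversal of the index. Hence
\begin{equation}\label{eq:shuffle}
Z(\bl)Z(\bl')\equiv\sum_{\bm}Z(\bm)\pmod{2\cF},
\end{equation}
where $\bm$ runs over the shuffles of the sequences $\bl$ and $\bl'$, with multiplicity. This identifies $\cF/2\cF$ with the shuffle algebra.

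Finally, the proof of Theorem~\ref{thm:main}(1) shows that the span in $\cF/2\cF$ of all $Z(\bk)$ of depth at most $r$ has as a basis the Hoffman elements of depth at most $r$. There are $\binom r{n-2r}$ Hoffman indices of weight $n$ and depth $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
Every Hoffman index has a unique form $(\bm,\{2\}^j)$, where $\bm$ is empty or ends in $3$. By \eqref{eq:shuffle}, the product $Z(\{2\}^j)Z(\bm)$ is congruent modulo $2$ to $Z(\bm,\{2\}^j)$ plus Hoffman elements with fewer final entries $2$. These products are therefore a basis of $\cF/2\cF$.

By Proposition~\ref{prop:cong} we may replace each factor $Z(\bm)=Z(\bl,3)$ by $Z_S(1,\bl,2)$. Each $\cF_n$ is free of finite rank, so the elements
\[
Z(\{2\}^j)\qquad\text{and}\qquad Z(\{2\}^j)\,Z_S(1,\bl,2),\qquad j\geq0,\quad\bl\text{ a Hoffman index},
\]
are a $\Z_{(2)}$-basis of $\cF$. Their images are a $\Q$-basis of $\cH$. Since $\zm(\{2\}^j)$ is a nonzero multiple of $\zm(2)^j$, the basis elements with $j\geq1$ span the ideal $\zm(2)\cH$. Those with $j=0$ are thus a basis of the quotient. The statement on finite values follows from Theorem~\ref{thm:ahy}.
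\end{proof}

\begin{rem}\label{rem:odd}
The prime $2$ in Theorem~\ref{thm:motivic} cannot be replaced by any other prime. Euler's formula and $\zeta(\{2\}^j)=\pi^{2j}/(2j+1)!$ give
\[
\zm(2j)=(2j+1)\,2^{2j-1}\,|B_{2j}|\;\zm(\{2\}^j),
\]
where $B_{2j}$ is the Bernoulli number. For an odd prime $p$ and $j=p-1$, this coefficient has $p$-adic valuation $-1$ by the von Staudt--Clausen theorem.

Two related questions remain open. The linear independence of the real numbers $\zeta(\bl)$ is not known, which is why Theorem~\ref{thm:main} asserts only that suitable coefficients exist. Also, the space studied in \cite{Machide} is defined by the double shuffle relations alone. It surjects onto $\cF/2\cF$, and we do not prove that this map is injective.
\end{rem}

\end{document}
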